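\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cInd}{\textrm{c-}\mathrm{Ind}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\buil}{\mathscr{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
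\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Distinction reduces to depth zero]{Distinction by the fixed points of an involution reduces to depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a tamely ramified $p$-adic group, with $p$ odd and prime to the order of the Weyl group, and let $H$ be the fixed-point subgroup of an involution. For every irreducible representation $\pi$ of $G$, we express $\Hom_H(\pi,\mathbb{C})$ as an explicit finite sum of spaces of the same kind attached to a depth-zero representation of a twisted Levi subgroup. This extends the formula of Hakim and Murnaghan from supercuspidal representations to the whole smooth dual. The same reduction holds for Ext groups, for the discrete series of $H\backslash G$, and for the Plancherel decomposition of $L^2(H\backslash G)$.
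\end{abstract}
\maketitle

The work of Yu, Kim--Yu and Fintzen \cite{Yu,KY,Fin1} attaches two pieces of information to an irreducible representation $\pi$ of a tame $p$-adic group $G$. One is a \emph{truncated datum} $\Sigma$, which records everything of positive depth. The other is a depth-zero type for a twisted Levi subgroup $G^0$. If $H$ is the subgroup of $G$ fixed by a finite group of automorphisms, one would like to read off from these how $\pi$ restricts to $H$.

Latham and Nevins \cite{LN} showed that when $\Sigma$ is stable under the automorphisms, its semisimple character restricts to a semisimple character of $H$. In this way they found some of the inertial classes that occur in $\pi|_H$. Bourgeois and Nevins \cite{BN} have since shown that all semisimple characters of $H$ arise like this. These results concern one term of a Mackey decomposition, and two obstacles separate them from an exact branching law. The first, pointed out at the end of \cite{LN}, is to control all the other terms. The second is that a non-supercuspidal $\pi$ is only a small quotient of the representation induced from its type. One must therefore also follow the action of a Hecke algebra, which mixes the terms.

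The principal exact result is due to Hakim and Murnaghan \cite{HM} (see also \cite{HL}). For $H$ the fixed points of an involution and $\pi$ supercuspidal, they compute $\Hom_H(\pi,\mathbb{C})$, which is the multiplicity of $\pi$ in the functions on the symmetric space $H\backslash G$. Cuspidality is used twice: it makes $\pi$ compactly induced, and it forces the involutions that contribute to fix the relevant vertex of the building. It is a serious restriction, since many symmetric spaces, such as $\mathrm{Sp}_{2n}\backslash\mathrm{GL}_{2n}$, carry no supercuspidal representations at all. Murnaghan \cite{Mur} has used types to produce certain distinguished representations that need not be supercuspidal. In this paper we obtain the multiplicity formula for all representations.

Assume that $p$ is odd and does not divide the order of the Weyl group. The representations generated by the semisimple characters of $\Sigma$, taken at all points of the building of $G^0$, form a direct factor $\Rep_\Sigma(G)$ of the category of smooth representations. Every irreducible representation lies in such a factor. In Theorem~\ref{thm:equiv} we construct an equivalence
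\[
\Rep_\Sigma(G)\longrightarrow\Rep_0(G^0),\qquad \pi\longmapsto\pi^0,
\]
onto the category of depth-zero representations of $G^0$. We claim no priority for the existence of such an equivalence. Block by block, it is a theorem of Adler, Fintzen, Mishra and Ohara \cite{AFMO}, and Chinello \cite{Chi} treated inner forms of $\mathrm{GL}_n$. Dat and Fintzen have announced a general version which, like ours, uses coefficient systems on the building of $G^0$. What we need is a model of the equivalence in which functions on $H\backslash G$ can be computed.

Let $\sigma$ be an involution of $G$, let $H=G^\sigma$, and let $\chi$ be a depth-zero character of $H$. The datum $\Sigma$ includes a twisted Levi sequence and determines a character $\phi$ of $G^0$. Call $\Sigma$ \emph{$\sigma$-symmetric} if $\sigma$ preserves the sequence and inverts the positive-depth part of $\phi$. For $g\in G$ put $\sigma_g=\Int(g)^{-1}\circ\sigma\circ\Int(g)$, and set
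\[
\X=\{g\in G\mid \Sigma\text{ is $\sigma_g$-symmetric}\}.
\]
This is a finite union of $(H,G^0)$-double cosets. Each $g\in\X$ gives a symmetric subgroup $H_g=G^0\cap g^{-1}Hg$ of $G^0$ and an explicit depth-zero character $\chi_g$ of $H_g$, defined in \eqref{eq:chig}.

\begin{maintheorem}[Theorem~\ref{thm:main}]
For every $\pi$ in $\Rep_\Sigma(G)$ there is a natural isomorphism
\[
\Hom_H(\pi,\chi)\cong\bigoplus_{g\in H\backslash\X/G^0}\Hom_{H_g}(\pi^0,\chi_g),
\]
and the same holds with $\Ext^n$ in place of $\Hom$, for every $n$.
\end{maintheorem}

The isomorphism comes from restricting functions from $G$ to $\X$, so it respects supports and, as it turns out, $L^2$-norms.

\begin{maintheorem}[Theorem~\ref{thm:L2}]
Let $\chi$ be unitary. The map $\pi\mapsto\pi^0$ carries the Plancherel decomposition of the $\Sigma$-part of $L^2(H\backslash G,\chi)$ to that of the depth-zero part of $\bigoplus_g L^2(H_g\backslash G^0,\chi_g)$. For irreducible $\pi$ with unitary central character, the isomorphism above matches the functionals that are square-integrable, or compactly supported, modulo the centre of $G$.
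\end{maintheorem}

Thus every discrete series representation of $H\backslash G$, and every relatively supercuspidal representation in the sense of Kato and Takano \cite{KT}, comes from one of depth zero on a symmetric space of a twisted Levi subgroup. This is the analogue for symmetric spaces of the reduction to depth zero given by Yu's construction and its exhaustion. We also find that $\Rep_\Sigma(G)$ contains a distinguished irreducible representation exactly when $\X$ is nonempty.

The proofs rest on one observation. The $F$-vector space $\fg/\fg^0$ is symplectic, and the Heisenberg representations attached to the various points $x$ of the building of $G^0$ all sit inside its Weil representation, as the vectors fixed by lattices. An involution for which $\Sigma$ is symmetric determines a Lagrangian subspace of $\fg/\fg^0$, and hence one linear form on the Weil representation. This form computes the Mackey terms at every $x$, whether or not the involution fixes $x$. Since it does not depend on $x$, compatibility with Hecke operators requires no calculation.

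Section~\ref{S:notation} fixes notation. Section~\ref{S:data} places the Heisenberg representations inside the Weil representation, and Section~\ref{S:sym} analyses a single Mackey term. In Section~\ref{S:coef} we assemble the terms and obtain the equivalence, by viewing $G$ as a symmetric space for $G\times G$. The main theorems are proved in Section~\ref{S:res}, which ends with a description of what they leave open.

\section{Notation}\label{S:notation}

Let $F$ be a non-archimedean local field of odd residual characteristic $p$, with integers $\mathfrak{o}$, maximal ideal $\fp$ and residue field $\mathfrak{f}$. Fix a character $\psi$ of $F$ of conductor $\fp$. Algebraic groups are written in boldface, their groups of $F$-points in italics, and their Lie algebras in gothic letters. Representations are smooth and complex.

Throughout, $\bG$ is a connected reductive $F$-group that splits over a tame extension, and $p$ does not divide the order of its absolute Weyl group. Every twisted Levi subgroup is then tame \cite[Lem.~2.2]{Fin1}. We write $\buil$ for the reduced building of $G$, on which $\mathrm{Aut}_F(\bG)$ acts. The Moy--Prasad filtrations are $G_{x,t}$ and $\fg_{x,t}$, with quotients $G_{x,t:t'}$ and $\fg_{x,t:t'}$. An \emph{involution} is an $F$-automorphism $\sigma$ of $\bG$ with $\sigma^2=1$. We write $A^\sigma$ for the set of $\sigma$-fixed elements of $A$, \emph{even when $A$ is not $\sigma$-stable}.

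We use three groups of standard facts. Our hypotheses pass to twisted Levi subgroups and derived groups, so the facts apply to these too.

\smallskip
(A) Let $\mathbf{Z}$ be the connected centre of $\bG$. The isogeny $\mathbf{Z}\times\bG_{\mathrm{sc}}\to\bG$ has degree prime to $p$. Hence $G_{x,t}=Z_t\times(G_\der)_{x,t}$ for $t>0$, and similarly for Lie algebras. Every character of $G$ is trivial on $(G_\der)_{x,0+}$ \cite[\S3.1, \S3.5]{Kal}. The Lie algebra $\fg_\der$ has trivial centre. Its normalized Killing form $B$ is invariant under all automorphisms of $\bG$, and identifies $\fg_\der$ with its dual compatibly with all Moy--Prasad filtrations; see \cite[\S4]{AR}.

\smallskip
(B) Any two points $x,y\in\buil$ lie in the apartment, over a finite tame Galois extension $E$, of some maximal $F$-torus $\mathbf{T}$. Consider the groups $\bG(E)_{x,f}$ and $\bG(E)_{y,f}$ of \cite[\S2]{Yu}, where $f$ is a Galois-invariant concave function with $f(0)>0$. Each is the product, with unique factorization in the order of a big cell, of its intersections with $\mathbf{T}(E)$ and the root groups. The intersection of two such groups is therefore computed factor by factor, and is again of this form. These groups, and the corresponding lattices, have trivial $H^1(\mathrm{Gal}(E/F),-)$ \cite[Prop.~2.2]{Yu}.

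The Moy--Prasad isomorphisms are also defined factor by factor. They do not depend on $\mathbf{T}$, so they commute with automorphisms of $\bG$. Suppose that a pair of concave functions gives Moy--Prasad isomorphisms $K_z/K_{z+}\cong\mathfrak{k}_z/\mathfrak{k}_{z+}$ for $z=x,y$. Then
\begin{equation}\label{eq:MP}
K_x\cap K_y\ \text{ and }\ \mathfrak{k}_x\cap\mathfrak{k}_y\ \text{ have the same image in }\ \mathfrak{k}_x/\mathfrak{k}_{x+}\times\mathfrak{k}_y/\mathfrak{k}_{y+}.
\end{equation}
Indeed, over $E$ this holds for each factor, and it descends to $F$ because the two kernels have trivial $H^1$.

\smallskip
(C) If a finite group $\Delta$ of order prime to $p$ acts compatibly on a pro-$p$ group and on a torsor under it, then the torsor has a fixed point. Consequently, an equivariant surjection of pro-$p$ groups is surjective on fixed points. Likewise $(KK')^\Delta=K^\Delta K'^\Delta$ for $\Delta$-stable pro-$p$ subgroups $K,K'$ of a group.

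\section{Data and Heisenberg representations}\label{S:data}

We index data as in \cite{LN}, but omit the point of the building, because it has to vary.

\begin{definition}
A \emph{truncated datum} $\Sigma=(\vec G,\vec r,\vec X,\vec\phi)$ consists of:
\begin{enumerate}[(i)]
\item twisted Levi subgroups $\bG^0\subsetneq\cdots\subsetneq\bG^d\subseteq\bG^{d+1}=\bG$;
\item real numbers $0<r_0<\cdots<r_d$, for which we put $s_i=r_i/2$;
\item $\bG^i$-invariant elements $X^i\in(\fg^i)^*$ of depth $-r_i$, such that $X^i(d\alpha^\vee(1))$ has valuation $-r_i$ for every root $\alpha$ of $\bG^{i+1}$ outside $\bG^i$;
\item unitary characters $\phi^i$ of $G^i$ of depth $r_i$, given on $G^i_{x,s_i+:r_i+}$ by $\psi\circ X^i$.
\end{enumerate}
We allow $d=-1$, in which case $\bG^0=\bG$. We put $\phi=\prod_i\phi^i|_{G^0}$.
\end{definition}

By (A), condition (iv) does not depend on $x$. Unitarity costs nothing, as it can be arranged without changing $\phi^i$ on compact subgroups. Fix $\Sigma$, and let $\buil^0\subset\buil$ be the image of the extended building of $G^0$. From now on $x$ and $y$ denote points of $\buil^0$.

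Let $\mathbf{Z}^i$ be the connected centre of $\bG^i$, and let $\mathbf{D}^i$ be the derived group of $\bG^{i+1}$. Then $\fd^i=\fm^i\oplus\fn^i$, where $\fm^i=\fd^i\cap\fg^i$ and $\fn^i$ is the sum of the nontrivial isotypic components for $\mathbf{Z}^i$. The centre $\fs^i$ of $\fm^i$ is the Lie algebra of $\mathbf{S}^i=(\mathbf{Z}^i\cap\mathbf{D}^i)^\circ$. Extend $X^i$ by zero on $\fn^i$, and write $X^i|_{\fd^i}=B(\xi_i,\cdot)$ with $\xi_i\in\fs^i$. Condition (iii) gives
\begin{equation}\label{eq:ad}
\ad(\xi_i)\,\fn^i_{x,t}=\fn^i_{x,t-r_i}\qquad\text{for all $x$ and $t$.}
\end{equation}
On $S^i_{r_i}$ the characters $\phi^k$ with $k>i$ are trivial by (A), and those with $k<i$ are trivial by depth. Hence
\begin{equation}\label{eq:leading}
\phi|_{Z^0_{0+}}\ \text{ determines }\ \xi_i\ \text{ modulo }\ \fs^i_{-r_i+}.
\end{equation}
Congruences involving $\xi_i$ will always be taken modulo this lattice.

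Let $N^i_x$ and $N^i_{x+}$ be the intersections with $D^i$ of Yu's groups $(G^i,G^{i+1})_{x,(r_i,s_i)}$ and $(G^i,G^{i+1})_{x,(r_i,s_i+)}$. They correspond to the lattices $\fm^i_{x,r_i}\oplus\fn^i_{x,s_i}$ and $\fm^i_{x,r_i}\oplus\fn^i_{x,s_i+}$. Put $U_x=G^0_{x,0+}$ and
\begin{align*}
J_x&=U_xG^1_{x,s_0}\cdots G^{d+1}_{x,s_d}=U_xN^0_x\cdots N^d_x,\\
J_{x+}&=U_xG^1_{x,s_0+}\cdots G^{d+1}_{x,s_d+}=U_xN^0_{x+}\cdots N^d_{x+}.
\end{align*}
These are pro-$p$ groups, each factor normalizes the later ones, and $J_x\cap G^0=U_x$. The group $J_{x+}$ is denoted $H_+(\Sigma)$ in \cite{LN}. It carries the \emph{semisimple character} $\theta_x=\prod_i\hat\phi^i$ of \cite[\S4]{Yu}. By (A) and a comparison of depths, $\theta_x$ equals $\phi$ on $U_x$ and $\psi\circ X^i$ on $N^i_{x+}$.

Give $\fn=\bigoplus_i\fn^i$ the $G^0$-invariant symplectic form $\langle Y,Y'\rangle=\sum_iX^i([Y_i,Y_i'])$, and set
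\[
L_x=\bigoplus_i\fn^i_{x,s_i},\qquad L_{x+}=\bigoplus_i\fn^i_{x,s_i+},\qquad \W_x=L_x/L_{x+}.
\]
By \eqref{eq:ad}, the lattices $L_x$ and $L_{x+}$ are each other's annihilators under $\psi\langle\cdot,\cdot\rangle$. So $\W_x$ is a symplectic space over $\mathfrak{f}$. The Moy--Prasad isomorphisms for the groups $N^i_x$ combine to give a surjective homomorphism $J_x\to\W_x$, $j\mapsto\bar\jmath$, with kernel $J_{x+}$.

The following lemma is a version of the special isomorphisms of \cite[\S11]{Yu} and \cite[\S3.3]{HM}.

\begin{lemma}\label{lem:gamma}
There are canonical functions $\gamma^i_x\colon N^i_x\to\mathfrak{f}$ that are given on $N^i_{x+}$ by $X^i$ modulo $\fp$ and satisfy
\[
\gamma^i_x(nn')=\gamma^i_x(n)+\gamma^i_x(n')+\tfrac12\langle\bar n,\bar n'\rangle.
\]
They have the following properties.
\begin{enumerate}[(i)]
\item $\gamma^i_x=\gamma^i_y$ on $N^i_x\cap N^i_y$.
\item Suppose that $a\in\mathrm{Aut}_F(\bG)$ preserves $\bG^i$ and $\bG^{i+1}$, that $ax=y$, and that $a\xi_i\equiv\pm\xi_i$. Then $\gamma^i_y\circ a=\pm\gamma^i_x$.
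\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\mathbf{T}\subset\bG^0$ and $E$ as in (B). Let $\Delta^i$ be the group of elements of $\mathbf{Z}^i(E)$ of finite order prime to $p$. Enlarge $E$ so that no root of $\bG$ outside $\bG^i$ is trivial on $\Delta^i$. Write $N\supset N_+$ for the analogues of $N^i_x\supset N^i_{x+}$ over $E$.

The form $X^i$ induces a homomorphism $\bar X\colon N_+\to\mathfrak{f}_E$, and $\bar X([n,n'])=\langle\bar n,\bar n'\rangle$ for $n,n'\in N$; see \cite[Lem.~11.1]{Yu}. So $N/\ker\bar X$ is a $p$-group of class at most two, and the law $n*n'=nn'[n,n']^{-1/2}$ makes it abelian. It is generated by the images of $N_+$ and of root elements, and these have order dividing $p$. It is therefore an $\mathbb{F}_p$-vector space.

The functions $N\to\mathfrak{f}_E$ that extend $\bar X$ and satisfy the displayed identity are the linear extensions of $\bar X$ to this vector space. Since $\Delta^i$ has order prime to $p$ and fixes no nonzero vector of $N/N_+$, exactly one of them is $\Delta^i$-invariant. By uniqueness it is Galois-equivariant and compatible with enlarging $E$. Let $\gamma^i_x$ be its restriction to $N^i_x$. As $\bar X$ depends only on the congruence class of $\xi_i$, uniqueness also gives (ii).

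For (i), work over $E$. By \eqref{eq:MP}, the two images of an element of the intersection are represented by a single vector of $\fn\otimes E$. Hence $\gamma^i_x-\gamma^i_y$ is a homomorphism on the intersection. It vanishes on the factors lying in $\mathbf{T}$ or in root groups of $\bG^i$, where both functions are given by $X^i$. It vanishes on the other root factors by $\Delta^i$-invariance.
\end{proof}

Let $(\omega,\Omega)$ be the irreducible smooth unitary Heisenberg representation of the $F$-vector space $\fn$, so that
\[
\omega(Y)\omega(Y')=\psi(\tfrac12\langle Y,Y'\rangle)\,\omega(Y+Y').
\]
Let $\Omega_x$ be the subspace fixed by $L_{x+}$. For $Y\in L_x$, the action of $\omega(Y)$ on $\Omega_x$ depends only on the image of $Y$ in $\W_x$. This makes $\Omega_x$ the irreducible Heisenberg representation of $\W_x$, of dimension $|\W_x|^{1/2}$; see \cite[Ch.~2]{MVW}.

For $j=un_0\cdots n_d$, with $u\in U_x$ and $n_i\in N^i_x$, define
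\begin{equation}\label{eq:eta}
c_x(j)=\phi(u)\prod_i\psi(\gamma^i_x(n_i)),\qquad \eta_x(j)=c_x(j)\,\omega(\bar\jmath)|_{\Omega_x}.
\end{equation}
The earlier factors fix $\gamma^i_x$ and act trivially on $N^i_x/N^i_{x+}$. So \eqref{eq:eta} defines a representation of the iterated semidirect product of $U_x,N^0_x,\dots,N^d_x$. If $un_0\cdots n_d=1$, then each $n_i$ lies in $N^i_{x+}$ and the formula gives $\theta_x(1)=1$. Thus $\eta_x$ is a representation of $J_x$. It is the unique irreducible one containing $\theta_x$.

\begin{lemma}\label{lem:two}
For all $x,y\in\buil^0$:
\begin{enumerate}[(i)]
\item $J_x\cap J_y=(U_x\cap U_y)\prod_i(N^i_x\cap N^i_y)$;
\item $J_x\cap J_y$ and $L_x\cap L_y$ have the same image in $\W_x\times\W_y$, and $c_x=c_y$ on $J_x\cap J_y$;
\item $J_xJ_y\cap G^0=U_xU_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep the notation of the previous proof. Over $E$, the right side of (i) is a group that contains every factor of the left side, so equality holds. It descends to $F$ one $i$ at a time, since the overlaps $N^i_x(E)\cap N^i_y(E)\cap\bG^i(E)$ have trivial $H^1$. Part (ii) follows from (i), \eqref{eq:MP} and Lemma~\ref{lem:gamma}(i).

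For (iii), let $u\in J_xJ_y\cap G^0$. The set $\{a\in J_x(E)\mid au\in J_y(E)\}$ is a torsor under $J_x(E)\cap J_y(E)$, and it is stable under conjugation by $\Delta^0$. We have $J_x(E)^{\Delta^0}=U_x(E)$. By (C), the $\Delta^0$-fixed points of the torsor therefore form a torsor under $U_x(E)\cap U_y(E)$. This has an $F$-point by (B).
\end{proof}

We next let $G^0$ act on $\Omega$. This step plays the role that the quadratic character of \cite{FKS} plays in \cite{AFMO}.

\begin{lemma}\label{lem:split}
There is a smooth unitary action $\omega$ of $G^0$ on $\Omega$ such that $\omega(g)\omega(Y)\omega(g)^{-1}=\omega(gY)$, and such that $U_x$ acts trivially on $\Omega_x$ for every $x$.
\end{lemma}

\begin{proof}
Decompose $\fn$ orthogonally according to the orbits of $\mathrm{Gal}(E/F)\times\{\pm1\}$ on the weights $a$ of $\mathbf{Z}^0$. If $-a$ is not a Galois conjugate of $a$, the corresponding summand is the sum of two $G^0$-stable Lagrangians. Otherwise it is a vector space over the field of definition of $a$, its symplectic form is the trace of a skew-hermitian form, and $G^0$ acts through the unitary group. The metaplectic extension by the circle group splits over Siegel Levi subgroups and over unitary groups \cite[Ch.~3]{MVW}, \cite{Kud}. This gives an action with the first property.

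Write $\omega(g)=t\hat g$, with $|t|=1$ and $\hat g$ in the metaplectic double cover $\widehat{\mathrm{Sp}}(\fn)$. Then $\nu(g)=t^2$ is a character of $G^0$. Let $p^m$ be its order on $Z^0_{0+}$, and twist $\omega$ by $\nu^{-(p^m+1)/2}$. By (A), we now have $\omega(U_x)\subset\widehat{\mathrm{Sp}}(\fn)$ for every $x$.

The group $U_x$ acts trivially on $\W_x$. It therefore acts on $\Omega_x$ by scalars, and it stabilizes any self-dual lattice $L$ between $L_{x+}$ and $L_x$. The stabilizer of $L$ has a lift to $\widehat{\mathrm{Sp}}(\fn)$ that acts trivially on the line $\Omega^L\subset\Omega_x$ \cite[Ch.~2, II.8--10]{MVW}. Two lifts of a pro-$p$ group to a double cover coincide, so the scalars are trivial.
\end{proof}

Fix such an action, and put $\kappa=\phi\otimes\omega$, a representation of $G^0$ on $\Omega$. By Lemma~\ref{lem:gamma}(ii), $\kappa(g)$ maps $\Omega_x$ to $\Omega_{gx}$ and carries $\eta_x(j)$ to $\eta_{gx}(gjg^{-1})$. Moreover $\kappa(u)|_{\Omega_x}=\eta_x(u)$ for $u\in U_x$. So $\kappa$ and $\eta_x$ combine to give a representation $\kappa_x$ of $G^0_xJ_x$ on $\Omega_x$.

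Write $x\prec y$ if, for each $i$ and each $t\in\{0,s_0,\dots,s_d\}$, we have
\[
G^i_{x,t+}\subset G^i_{y,t+}\subset G^i_{y,t}\subset G^i_{x,t},
\]
and the same inclusions of lattices. This relation is $G^0$-invariant. For a given $x$, it holds for all $y$ near $x$.

Suppose that $x\prec y$. Then $\Omega_y\subset\Omega_x$, the group $U_y$ fixes $x$, and $J_x\cap J_y=U_xN^0_y\cdots N^d_y$. This intersection contains $J_{x+}$, so by Lemma~\ref{lem:two}(ii) it is the preimage of $L_y/L_{x+}$ in $J_x$. In particular,
\begin{equation}\label{eq:index}
[J_x:J_x\cap J_y]=[L_x:L_y]=\frac{\dim\Omega_x}{\dim\Omega_y},\qquad [J_y:J_x\cap J_y]=[U_y:U_x].
\end{equation}
Statements like the next one are familiar in the theory of types; compare \cite[\S6]{KY}.

\begin{proposition}\label{prop:adj}
If $x\prec y$, then the inclusion $\Omega_y\subset\Omega_x$ induces an isomorphism $\Ind_{J_y}^{U_yJ_x}\eta_y\cong\kappa_x|_{U_yJ_x}$.
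\end{proposition}

\begin{proof}
The inclusion is equivariant for $U_y$ by Lemma~\ref{lem:split}, and for $J_x\cap J_y$ by Lemma~\ref{lem:two}(ii). These two groups generate $J_y$. The induced map is onto because $\eta_x$ is irreducible, and the dimensions agree by \eqref{eq:index}.
\end{proof}

\section{$\sigma$-symmetric truncated data}\label{S:sym}

In this section we determine $\Hom_{J_x^\sigma}(\eta_x,\mathbb{C})$ for an arbitrary involution $\sigma$ and an arbitrary point $x$. The following notion is a variant of the weak symmetry of \cite{HM}.

\begin{definition}
The datum $\Sigma$ is \emph{$\sigma$-symmetric} if $\sigma(\bG^i)=\bG^i$ for all $i$, and $\phi\circ\sigma=\phi^{-1}$ on $Z^0_{0+}$.
\end{definition}

As $p$ is odd, the second condition says that $\phi$ is trivial on $(Z^0_{0+})^\sigma$.

Suppose that $\Sigma$ is $\sigma$-symmetric. Then $\sigma$ preserves $\buil^0$ and each $\fn^i$, and $\sigma(J_x)=J_{\sigma x}$. By \eqref{eq:leading} we have $\sigma\xi_i\equiv-\xi_i$. Hence (A) and Lemma~\ref{lem:gamma}(ii) give
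\begin{equation}\label{eq:csigma}
c_{\sigma x}(\sigma j)=c_x(j)^{-1}\qquad(j\in J_x).
\end{equation}

Because $\sigma\xi_i\equiv-\xi_i$ is only a congruence, $\fn^\sigma$ needs a small correction to become Lagrangian. Put $\xi_i'=\frac12(\xi_i-\sigma\xi_i)$, so that $\xi_i'\equiv\xi_i$. On each weight space of $\mathbf{Z}^i$ in $\fn^i\otimes E$, the operator $\ad(\xi_i)^{-1}\ad(\xi_i')$ is a scalar in $1+\fp_E$, and opposite weights give the same scalar. Taking square roots in $1+\fp_E$ defines an $F$-linear automorphism $R$ of $\fn$. It commutes with $G^0$, preserves every $L_x$ and $L_{x+}$, and acts trivially on every $\W_x$. Moreover,
\[
\langle RY,RY'\rangle=\sum_iB(\xi'_i,[Y_i,Y'_i]).
\]
The involution $\sigma$ negates the right side, so both of its eigenspaces are isotropic for that form. Therefore
\[
\Lambda_\sigma=R(\fn^\sigma)
\]
is a Lagrangian subspace of $\fn$. Its formation commutes with conjugating $\sigma$ by $G^0$.

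Up to a scalar there is one nonzero linear form $\ell_\sigma$ on $\Omega$ invariant under $\omega(\Lambda_\sigma)$. It is evaluation at $0$ in the Schr\"odinger model on $\fn/\Lambda_\sigma$. In this model, the elements of $\Omega_x$ have constant absolute value on the cosets of $\Lambda_\sigma+L_{x+}$, and one of them has support exactly $\Lambda_\sigma+L_{x+}$. So for a suitable Haar measure on $\fn/\Lambda_\sigma$,
\begin{equation}\label{eq:ellnorm}
\|\ell_\sigma|_{\Omega_x}\|^2=\vol\big((\Lambda_\sigma+L_{x+})/\Lambda_\sigma\big)^{-1}\qquad\text{for all $x$.}
\end{equation}
In particular $\ell_\sigma|_{\Omega_x}\neq0$. The group $(G^0)^\sigma$ preserves $\Lambda_\sigma$, so it has a character $\varepsilon_\sigma$ defined by
\begin{equation}\label{eq:eps}
\ell_\sigma\circ\omega(h)=\varepsilon_\sigma(h)\,\ell_\sigma.
\end{equation}
By Lemma~\ref{lem:split}, $\varepsilon_\sigma$ is trivial on every $U_x^\sigma$.

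\begin{proposition}\label{prop:one}
Let $\Sigma$ be $\sigma$-symmetric. For every $x$, the groups $J_x^\sigma$ and $\Lambda_\sigma\cap L_x$ have the same image in $\W_x$, and $\Hom_{J_x^\sigma}(\eta_x,\mathbb{C})$ is the line spanned by $\ell_\sigma|_{\Omega_x}$.
\end{proposition}

\begin{proof}
Put $y=\sigma x$. The groups $J_x\cap J_y$ and $L_x\cap L_y$ are $\sigma$-stable, with fixed points $J_x^\sigma$ and $L_x^\sigma$. By Lemma~\ref{lem:two}(ii), they map equivariantly onto the same subgroup of $\W_x\times\W_y$. By (C), $J_x^\sigma$ and $L_x^\sigma$ then have the same image in $\W_x$. It is also the image of $R(L_x^\sigma)=\Lambda_\sigma\cap L_x$.

This image is Lagrangian, since the annihilator of $(\Lambda_\sigma\cap L_x)+L_{x+}$ is $(\Lambda_\sigma+L_{x+})\cap L_x$, which is the same group. So the linear forms on $\Omega_x$ invariant under $\omega(\Lambda_\sigma\cap L_x)$ form a line, and it contains $\ell_\sigma|_{\Omega_x}$.

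Finally, let $j\in J_x^\sigma$. Lemma~\ref{lem:two}(ii) and \eqref{eq:csigma} give $c_x(j)=c_y(j)=c_y(\sigma j)=c_x(j)^{-1}$. As $c_x(j)$ has $p$-power order, it equals $1$. Thus $\eta_x(j)=\omega(\bar\jmath)$, and the proposition follows.
\end{proof}

The converse is proved for cuspidal data in \cite[\S5]{HM}. Our argument uses the same approximation, which goes back to \cite[\S8]{Yu}.

\begin{proposition}\label{prop:support}
Let $\sigma$ be an involution such that $\Hom_{J_x^\sigma}(\eta_x,\mathbb{C})\neq0$. Then $\Sigma$ is symmetric for some $J_x$-conjugate of $\sigma$.
\end{proposition}

\begin{proof}
The hypothesis is preserved when $\sigma$ is conjugated by $J_x$, and it implies that $\theta_x$ is trivial on $J_{x+}^\sigma$. It is enough to conjugate $\sigma$ so that it preserves every $\bG^i$, since $\phi$ is then trivial on $(Z^0_{0+})^\sigma$. Suppose inductively that $\sigma$ preserves $\bG^{i+1},\dots,\bG^{d+1}$, and that $\bG^i\neq\bG^{i+1}$. We work in $\mathbf{D}=\mathbf{D}^i$, and drop the index $i$ from $\fd,\fm,\fn,\xi,r,s$.

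Let $\mathfrak{k}=\fm_{x,r}\oplus\fn_{x,s+}$ and take $Y\in\mathfrak{k}^\sigma$. Apply \eqref{eq:MP} to the isomorphisms $D_{z,s+:r+}\cong\fd_{z,s+:r+}$ at $z=x$ and $z=\sigma x$. Together with (C), it gives a $\sigma$-fixed element of $D_{x,s+}$ with the same image as $Y$ in $\fd_{x,s+:r+}$. That element lies in $N^i_{x+}$, so $\psi(B(\xi,Y))=1$.

Thus $\xi$ annihilates $\mathfrak{k}\cap\fd^\sigma$. The annihilator of this intersection is the sum of $\fm_{x,-r+}\oplus\fn_{x,-s}$ and the $(-1)$-eigenspace of $\sigma$. Hence there is an element
\[
\zeta\in\xi+\fm_{x,-r+}+\fn_{x,-s}\qquad\text{with}\qquad\sigma\zeta=-\zeta.
\]

Suppose that the $\fn$-component of $\zeta$ lies in $\fn_{x,t-r}$, where $t\geq s$. By \eqref{eq:ad} it equals $[\xi,Y]$ for some $Y\in\fn_{x,t}$. Conjugate $\zeta$ by an element of $D_{x,t}$ that represents $Y$ modulo $\fd_{x,t+}$. This changes $\zeta$ by $[Y,\xi]$ modulo $\fd_{x,(t-r)+}$, and so moves its $\fn$-component into $\fn_{x,(t-r)+}$. The process converges. After conjugating both $\zeta$ and $\sigma$ by an element of $D_{x,s}\subset J_x\cap G^{i+1}$, we may therefore assume that $\zeta\in\xi+\fm_{x,-r+}$.

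Now $\ad(\zeta)$ preserves $\fm$ and $\fn$. Its eigenvalues on $\fm$ have valuation greater than $-r$. By \eqref{eq:ad}, its eigenvalues on $\fn$ have valuation exactly $-r$. Since $\sigma$ carries $\ad(\zeta)$ to its negative, $\sigma$ preserves $\fm$, and hence also the centre $\fs^i$ of $\fm$. The connected centralizer of $\fs^i$ in $\bG^{i+1}$ is $\bG^i$. So $\sigma$ preserves $\bG^i$, which completes the induction.
\end{proof}

It remains to see how far this conjugate is unique. Recall that $\sigma_g=\Int(g^{-1}\sigma(g))\circ\sigma$.

\begin{lemma}\label{lem:unique}
Let $\Sigma$ be $\sigma$-symmetric.
\begin{enumerate}[(i)]
\item For $g\in G$, the datum $\Sigma$ is $\sigma_g$-symmetric if and only if $g^{-1}\sigma(g)\in G^0$. Such $g$ form finitely many $(G^\sigma,G^0)$-double cosets.
\item If $j\in J_x$ and $\Sigma$ is $\sigma_j$-symmetric, then $j\in J_x^\sigma U_x$.
\end{enumerate}
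\end{lemma}

\begin{proof}
(i) The condition is clearly sufficient. Conversely, if $\Sigma$ is $\sigma_g$-symmetric, then $u=g^{-1}\sigma(g)$ normalizes every $\bG^i$ and fixes $\phi|_{Z^0_{0+}}$. By \eqref{eq:leading}, $u\xi_i\equiv\xi_i$. Suppose that $u\in G^{i+1}$. Modulo $\bG^i$, it is represented by an element of the Weyl group of $\bG^{i+1}$ that fixes the class of $\xi_i$. Under our hypothesis on $p$, the stabilizer of this class is the Weyl group of $\bG^i$ \cite[Lem.~8.1]{Yu}. So $u\in G^i$, and by induction $u\in G^0$.

The map $g\mapsto g^{-1}\sigma(g)\rtimes\sigma$ embeds the set of double cosets in the set of $G^0$-classes of elements of order two in $G^0\rtimes\mathbb{Z}/2$. This group acts properly and cocompactly on the extended building of $G^0$. Each such element is therefore conjugate into one of finitely many compact subgroups. These have open normal pro-$p$ subgroups, so their Sylow $2$-subgroups are finite. The number of classes is thus finite.

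(ii) Put $y=\sigma x$ and $u=j^{-1}\sigma(j)$. By (i) and Lemma~\ref{lem:two}(iii), $u\in U_xU_y$. So $\{a\in U_x\mid au\in U_y\}$ is a torsor under $U_x\cap U_y$. Since $\sigma(u)=u^{-1}$, it carries the involution $a\mapsto\sigma(au)$. By (C) there is a fixed point $a$. Then $a^{-1}\sigma(a)=u$, so $ja^{-1}\in J_x^\sigma$.
\end{proof}

\section{Coefficient systems associated to truncated data}\label{S:coef}

\begin{definition}
A \emph{coefficient system} is a $G^0$-equivariant family of vector spaces $(M_x)_{x\in\buil^0}$, in which $U_x$ acts trivially on $M_x$, together with an equivariant family of isomorphisms $M_x^{U_y}\to M_y$ for $x\prec y$.
\end{definition}

Coefficient systems form an abelian category $\mathcal{C}$, in which kernels, cokernels and sums are formed pointwise. A representation $M$ of $G^0$ gives the system $\cF^0M=(M^{U_x})_x$, with identity transition maps. A representation $(\pi,V)$ of $G$ gives a system $\cF V$, with
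\[
V_x=\Hom_{J_x}(\eta_x,V),\qquad g\cdot f=\pi(g)\circ f\circ\kappa(g)^{-1}\in V_{gx}.
\]
Its transition map is restriction from $\Omega_x$ to $\Omega_y$. This is an isomorphism from $V_x^{U_y}=\Hom_{U_yJ_x}(\kappa_x,V)$ to $V_y$, by Proposition~\ref{prop:adj}. Both $\cF$ and $\cF^0$ are exact and commute with direct sums.

Fix an involution $\sigma$ and a group $H$ with $(\bG^\sigma)^\circ(F)\subseteq H\subseteq G^\sigma$. The component group of $\bG^\sigma$ is a $2$-group, so $H$ contains every pro-$p$ subgroup of $G^\sigma$. Fix also a character $\chi$ of $H$ that has \emph{depth zero}, in the sense that it is trivial on $H\cap G_{z,0+}$ for every $z\in\buil$. All characters of finite order prime to $p$ qualify.

Define $\X$ and $H_g$ as in the introduction. The set $H\backslash\X/G^0$ is finite, by Lemma~\ref{lem:unique}(i) applied to a conjugate of $\sigma$. For $g\in\X$, abbreviate $\ell_g=\ell_{\sigma_g}$ and put
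\begin{equation}\label{eq:chig}
\chi_g(h)=\chi(ghg^{-1})\,\phi(h)^{-1}\,\varepsilon_{\sigma_g}(h)^{-1}\qquad(h\in H_g).
\end{equation}
Each of the three factors has depth zero.

\begin{theorem}\label{thm:key}
There is an isomorphism of coefficient systems
\[
\cF\big(\Ind_H^G\chi\big)\cong\cF^0\Big(\bigoplus_{g\in H\backslash\X/G^0}\Ind_{H_g}^{G^0}\chi_g\Big).
\]
It restricts to an isomorphism of the subsystems given by compact induction.
\end{theorem}

\begin{proof}
Let $V=\Ind_H^G\chi$. Setting $\Phi(g)(v)=f(v)(g)$ identifies $V_x$ with the space of functions $\Phi\colon G\to\Omega_x^*$ such that
\[
\Phi(hgj)=\chi(h)\,\Phi(g)\circ\eta_x(j)\qquad(h\in H,\ j\in J_x).
\]
To give $\Phi$ on a double coset $HgJ_x$ is to give the value $\Phi(g)$, and this may be any linear form on $\Omega_x$ invariant under $J_x^{\sigma_g}$.

Consider also the functions $\Psi\colon\X\to\Omega^*$ with $\Psi(g)\in\mathbb{C}\ell_g$ and $\Psi(hg)=\chi(h)\Psi(g)$. The group $G^0$ acts on them by
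\[
(a\Psi)(g)=\Psi(ga)\circ\kappa(a)^{-1}.
\]
Let $M$ be the space of smooth vectors. For each double coset representative $g$, define $\Psi_g\colon G^0\to\mathbb{C}$ by $(a\Psi)(g)=\Psi_g(a)\ell_g$. By \eqref{eq:eps}, we have $\Psi_g(ha)=\chi_g(h)\Psi_g(a)$ for $h\in H_g$. The map $\Psi\mapsto(\Psi_g)_g$ identifies $M$ with $\bigoplus_g\Ind_{H_g}^{G^0}\chi_g$.

Let $\Phi\in V_x$. By Proposition~\ref{prop:one}, there is a unique $\Psi$ as above with
\begin{equation}\label{eq:restrict}
\Psi(g)|_{\Omega_x}=\Phi(g)\qquad\text{for all }g\in\X.
\end{equation}
The action of $G^0$ on $\cF V$ is given by the same formula as its action on the functions $\Psi$. So the maps $\Phi\mapsto\Psi$, for varying $x$, are $G^0$-equivariant. In particular $\Psi\in M^{U_x}$. These maps also commute with the transition maps, because \eqref{eq:restrict} remains true when both sides are restricted to $\Omega_y$.

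By Proposition~\ref{prop:support}, $\Phi$ vanishes outside $\X J_x$, so $\Phi\mapsto\Psi$ is injective. By Lemma~\ref{lem:unique}(ii), the natural map
\begin{equation}\label{eq:cosets}
H\backslash\X/U_x\longrightarrow H\backslash\X J_x/J_x
\end{equation}
is a bijection. Given $\Psi\in M^{U_x}$, Proposition~\ref{prop:one} therefore lets us define $\Phi\in V_x$ by imposing \eqref{eq:restrict} on a set of representatives for $H\backslash\X/U_x$. The image of this $\Phi$ agrees with $\Psi$ on the representatives, and hence everywhere. Finally, \eqref{eq:cosets} shows that $\Phi$ is supported on finitely many double cosets exactly when $\Psi$ is.
\end{proof}

We now turn to the equivalence of categories. Put $P_x=\cInd_{J_x}^G\eta_x$ and $P_x^0=\cInd_{U_x}^{G^0}\mathbb{C}$. These projective representations represent the functors $V\mapsto V_x$ and $M\mapsto M^{U_x}$. The $P^0_x$ generate the direct factor $\Rep_0(G^0)$ of depth-zero representations \cite{MP}. Let $\Rep_\Sigma(G)$ be the category of representations generated by their $\theta_x$-isotypic vectors, as $x$ ranges over $\buil^0$. These are the quotients of direct sums of the $P_x$.

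\begin{lemma}\label{lem:blocks}
The category $\Rep_\Sigma(G)$ is a product of Bernstein blocks, and $\cF$ vanishes on the other blocks. Every irreducible representation of $G$ lies in $\Rep_\Sigma(G)$ for some $\Sigma$.
\end{lemma}

\begin{proof}
Let $V$ be irreducible with $\cF V\neq0$. Among the points $x$ with $V_x\ne0$, choose one whose facet in the building of $G^0$ has maximal dimension. The unipotent radical of any proper parabolic subgroup of $G^0_{x,0:0+}$ has the form $U_y/U_x$, where $x\prec y$ and $y$ lies in a larger facet. For such $y$ we have $V_x^{U_y}\cong V_y=0$. Hence every irreducible constituent $\rho$ of $V_x|_{G^0_{x,0}}$ is cuspidal.

Moving $x$ slightly within its facet does not change $V_x$. We may thus assume that $x$ avoids the locally finite family of hyperplanes excluded by the genericity condition of \cite[\S3]{KY}. On $G^0_{x,0}J_x$, the representation $\kappa_x$ and Yu's Heisenberg--Weil lift both extend $\eta_x$, so they differ by a character of $G^0_{x,0:0+}$. Therefore $(G^0_{x,0}J_x,\rho\otimes\kappa_x)$ is one of the pairs constructed by Kim and Yu, and $V$ contains it. By \cite[Thm.~7.5]{KY}, together with \cite{Fin2}, this pair is a type: the irreducible representations containing it form a union of Bernstein components. All of them contain $\eta_x$.

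So the irreducible representations not killed by $\cF$ form a union of Bernstein components. Each $P_x$ is finitely generated and has all its irreducible quotients in these components, so it lies in the corresponding product of blocks. Conversely, a nonzero object of that product has an irreducible subquotient, and hence receives a nonzero map from one of the projectives $P_x$. So the $P_x$ generate the product.

The last assertion follows from Fintzen's theorem that every irreducible representation contains a Kim--Yu type \cite[Thm.~7.12]{Fin1}.
\end{proof}

\begin{lemma}\label{lem:gen}
There is an isomorphism $\cF P_x\cong\cF^0P^0_x$ that matches the tautological elements of the fibres at $x$. These elements generate the two systems.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:key} to $\bG\times\bG$, with the involution that exchanges the factors and with $\chi=1$. Take the datum with groups $\bG^i\times\bG^i$, elements $(-X^i,X^i)$ and characters $(\phi^i)^{-1}\boxtimes\phi^i$, and use $\omega^\vee\boxtimes\omega$ in Lemma~\ref{lem:split}. The Heisenberg representation at $(x,y)$ is then $\eta_x^\vee\boxtimes\eta_y$.

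By Lemma~\ref{lem:unique}(i) there is a single double coset, that of $1$. The Lagrangian is the diagonal, $\ell_1$ is the canonical pairing, and $\chi_1=1$. We obtain isomorphisms
\[
(P_x)_y=\Hom_{J_x\times J_y}\big(\eta_x^\vee\boxtimes\eta_y,C_c^\infty(G)\big)\cong C_c(U_x\backslash G^0/U_y)=(P_x^0)^{U_y}.
\]
For fixed $x$, they form an isomorphism of coefficient systems in the variable $y$. When $y=x$, the tautological elements span the functions supported on $J_x$ and on $U_x$ respectively. So they correspond after rescaling.

Let $e_z$ denote averaging over $U_z$, and let $v_x\in P^0_x$ be the tautological element. The space $(P_x^0)^{U_y}$ is spanned by the vectors $e_ygv_x$ with $g\in G^0$. By compactness, there is a subdivision $gx=z_0,z_1,\dots,z_n=y$ of the geodesic such that each consecutive pair is related by $\prec$ in one order or the other. Every subsystem containing $v_x$ then contains $e_{z_n}\cdots e_{z_1}gv_x$ in its fibre at $y$. Now $U_z\subset U_{z'}U_{z''}$ whenever $z$ lies on the geodesic $[z',z'']$; see \cite[Prop.~I.3.1]{SS}. Hence this vector equals $e_ygv_x$.
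\end{proof}

\begin{theorem}\label{thm:equiv}
The functors $\cF\colon\Rep_\Sigma(G)\to\mathcal{C}$ and $\cF^0\colon\Rep_0(G^0)\to\mathcal{C}$ are fully faithful and have the same essential image. Thus there is an equivalence $\pi\mapsto\pi^0$ from $\Rep_\Sigma(G)$ to $\Rep_0(G^0)$, characterized by $\cF\pi\cong\cF^0\pi^0$.
\end{theorem}

\begin{proof}
Consider the maps
\[
\Hom_G(P_x,V)\longrightarrow\Hom_{\mathcal{C}}(\cF P_x,\cF V)\longrightarrow V_x,
\]
where the second is evaluation at the tautological element. The composite is bijective, and the second map is injective by Lemma~\ref{lem:gen}. So the first is bijective.

By Lemma~\ref{lem:blocks}, every object of $\Rep_\Sigma(G)$ is the cokernel of a map between direct sums of the $P_x$. Since $\cF$ is exact and preserves sums, it is fully faithful. Its essential image consists of the cokernels of maps between direct sums of the $\cF P_x$. The same argument applies to $\cF^0$, and the two images agree by Lemma~\ref{lem:gen}.
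\end{proof}

\begin{remark}
By construction, for any representation $\rho$ of $G^0_x/U_x$ we have
\[
\Hom_{G^0_xJ_x}(\rho\otimes\kappa_x,\pi)\cong\Hom_{G^0_x}(\rho,\pi^0).
\]
So the equivalence matches each Kim--Yu type with its depth-zero part, up to the character by which $\kappa_x$ differs from Yu's lift. A different choice in Lemma~\ref{lem:split} twists $\pi^0$ and all the $\chi_g$ by the same depth-zero character of $G^0$.
\end{remark}

\section{Restricting representations to $G^\sigma$}\label{S:res}

We keep $\Sigma$, $H$ and $\chi$ as in Section~\ref{S:coef}. Sums over $g$ run over representatives for the finite set $H\backslash\X/G^0$.

\begin{theorem}\label{thm:main}
The equivalence of Theorem~\ref{thm:equiv} takes the component of $\Ind_H^G\chi$ in $\Rep_\Sigma(G)$ to the depth-zero component of $\bigoplus_g\Ind_{H_g}^{G^0}\chi_g$, and similarly for compact induction. For all $\pi$ in $\Rep_\Sigma(G)$ and all $n\geq0$, there are isomorphisms, natural in $\pi$,
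\[
\Ext^n_H(\pi,\chi)\cong\bigoplus_g\Ext^n_{H_g}(\pi^0,\chi_g).
\]
\end{theorem}

\begin{proof}
The functor $\cF$ sees only the component in $\Rep_\Sigma(G)$, and $\cF^0$ sees only the depth-zero component. The first assertion therefore follows from Theorems~\ref{thm:key} and~\ref{thm:equiv}.

Smooth induction is exact and is right adjoint to the exact functor of restriction. So $\Ext_H^n(\pi,\chi)=\Ext^n_G(\pi,\Ind_H^G\chi)$, and likewise for each $H_g\subset G^0$. These groups may be computed in the direct factors $\Rep_\Sigma(G)$ and $\Rep_0(G^0)$, where the equivalence identifies them.
\end{proof}

For example, if $\bG^0$ is a torus and $\pi$ is irreducible, then $\pi^0$ is a character. In this case $\dim\Hom_H(\pi,\chi)$ is the number of double cosets with $\pi^0|_{H_g}=\chi_g$.

To compare $L^2$-norms we need one computation of volumes.

\begin{lemma}\label{lem:vol}
Let $\Sigma$ be $\tau$-symmetric, for an involution $\tau$. Fix Haar measures on $G$, $G^\tau$, $G^0$ and $(G^0)^\tau$. Then the quantity
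\[
m_\tau(x)=\frac{\vol(J_x)}{\vol(J_x^\tau)}\cdot\frac{\vol(U_x^\tau)}{\vol(U_x)}\cdot\frac{\|\ell_\tau|_{\Omega_x}\|^2}{\dim\Omega_x}
\]
does not depend on $x$, and $\varepsilon_\tau$ is unitary.
\end{lemma}

\begin{proof}
As $\buil^0$ is connected, it suffices to compare points $x\prec y$. By \eqref{eq:index}, the ratio $\vol(J_x)/(\vol(U_x)\dim\Omega_x)$ is the same at $x$ and at $y$.

Put $b=[\Lambda_\tau\cap L_x:\Lambda_\tau\cap L_y]$. Since $J_x\cap J_y$ is the preimage of $L_y/L_{x+}$ in $J_x$, Proposition~\ref{prop:one} gives $[J_x^\tau:J_x^\tau\cap J_y^\tau]=b$. Next, Lemma~\ref{lem:two}(i) for the pair $y,\tau y$, together with (C), shows that $J_y^\tau=U_y^\tau\prod_i(N^i_y)^\tau$. As $N^i_y\subset J_x$, it follows that $[J_y^\tau:J_x^\tau\cap J_y^\tau]=[U_y^\tau:U_x^\tau]$. So $\vol(J_x^\tau)/\vol(U_x^\tau)$ is $b$ times the corresponding ratio at $y$.

By duality, $b=[\Lambda_\tau+L_{y+}:\Lambda_\tau+L_{x+}]$. Hence \eqref{eq:ellnorm} gives $\|\ell_\tau|_{\Omega_x}\|^2=b\,\|\ell_\tau|_{\Omega_y}\|^2$, and we conclude that $m_\tau(x)=m_\tau(y)$.

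All four groups are unimodular, so $m_\tau(hx)=|\varepsilon_\tau(h)|^2m_\tau(x)$ for $h\in(G^0)^\tau$. Thus $\varepsilon_\tau$ is unitary.
\end{proof}

From now on let $\chi$ be unitary, so that each $\chi_g$ is unitary. Write $L^2(H\backslash G,\chi)_\Sigma$ for the completion of the component of $\cInd_H^G\chi$ in $\Rep_\Sigma(G)$. Define $L^2(H_g\backslash G^0,\chi_g)_0$ in the same way from the depth-zero component.

Let $Z$ be the centre of $G$, and let $\pi$ be irreducible. Call $\lambda\in\Hom_H(\pi,\chi)$ \emph{cuspidal} if the functions $g\mapsto\lambda(\pi(g)v)$ have compact support in $ZH\backslash G$. If $Z$ acts unitarily, call $\lambda$ \emph{square-integrable} if their absolute values lie in $L^2(ZH\backslash G)$. We use the same words for elements of $\Hom_{H_g}(\pi^0,\chi_g)$, with the space $ZH_g\backslash G^0$. Here $Z$ is still the centre of $G$.

\begin{theorem}\label{thm:L2}
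Let $\chi$ be unitary.
\begin{enumerate}[(i)]
\item Let $\pi\in\Rep_\Sigma(G)$ be irreducible, and let $\lambda\in\Hom_H(\pi,\chi)$ correspond to $(\lambda_g)_g$ under Theorem~\ref{thm:main}. Then $\lambda$ is cuspidal if and only if every $\lambda_g$ is. If $\pi$ has unitary central character, the same holds for square-integrability.
\item Let $L^2(H\backslash G,\chi)_\Sigma\cong\int^\oplus n(\pi)\,\pi\,d\mu(\pi)$ be the decomposition into irreducible unitary representations. Then $\pi^0$ is unitarizable for $\mu$-almost all $\pi$, and
\[
\bigoplus_gL^2(H_g\backslash G^0,\chi_g)_0\cong\int^\oplus n(\pi)\,\pi^0\,d\mu(\pi).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Phi$ and $\Psi$ correspond as in \eqref{eq:restrict}, and let $a\in G^0$. Then $\Phi(ga)$ is the restriction to $\Omega_x$ of $\Psi_g(a)\,\ell_g\circ\kappa(a)$. Its norm is $|\Psi_g(a)|\,\|\ell_g|_{\Omega_{ax}}\|$. The volume of $H\backslash HgaJ_x$ is $\vol(J_{ax})/\vol(J_{ax}^{\sigma_g})$, and that of $H_g\backslash H_gaU_x$ is $\vol(U_{ax})/\vol(U_{ax}^{\sigma_g})$. By Lemma~\ref{lem:vol}, we can scale the measure on each $H_g$ so that $m_{\sigma_g}=1$. Then, for all $x$ and $a$,
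\begin{equation}\label{eq:isom}
\frac1{\dim\Omega_x}\int_{H\backslash HgaJ_x}\|\Phi\|^2=\int_{H_g\backslash H_gaU_x}|\Psi_g|^2.
\end{equation}

(i) Since $\pi$ and $\pi^0$ are irreducible, each property can be tested on any one nonzero vector. Choose $x$ and a nonzero $f\in\pi_x$. Let $\Phi$ be the image of $f$ under the map $\pi\to\Ind_H^G\chi$ defined by $\lambda$. By naturality, the $\Psi_g$ are the coefficients, with respect to the $\lambda_g$, of the vector in $(\pi^0)^{U_x}$ that corresponds to $f$. The bijection \eqref{eq:cosets} is $Z$-equivariant, and this proves the statement about supports.

For square-integrability, choose a discrete torsion-free subgroup $\Xi\subset Z$, inverted by $\sigma$, with $ZH/\Xi H$ compact. We may replace $Z$ by $\Xi$ in the definitions. The group $\Xi$ acts freely on both sides of \eqref{eq:cosets}. It remains to sum \eqref{eq:isom} over a set of representatives for its orbits.

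(ii) We use the usual passage between Plancherel decompositions and Hecke modules; compare \cite{BHK}. Choose points $x_1,\dots,x_k\in\buil^0$ above the vertices of a chamber of the reduced building of $G^0$. Then $P^0=\bigoplus_lP^0_{x_l}$ is a progenerator of $\Rep_0(G^0)$, and by Lemma~\ref{lem:gen} it corresponds to $P=\bigoplus_lP_{x_l}$. Let $\mathcal{A}$ be their common endomorphism algebra, which has countable dimension. Theorem~\ref{thm:main} gives an isomorphism of $\mathcal{A}$-modules
\[
\Hom_G\big(P,\cInd_H^G\chi\big)\cong\Hom_{G^0}\Big(P^0,\bigoplus_g\cInd_{H_g}^{G^0}\chi_g\Big),
\]
which is an isometry by \eqref{eq:isom}. Let $\mathscr{H}$ be the common completion. The algebra $\mathcal{A}$ acts on it by bounded convolution operators, and the image of $\mathcal{A}$ is closed under adjoints.

The decomposition for $G$ expresses $\mathscr{H}$ as $\int^\oplus n(\pi)\,\Hom_G(P,\pi)\,d\mu(\pi)$. The modules $\Hom_G(P,\pi)$ are finite-dimensional, simple and pairwise non-isomorphic. So this is the central decomposition of $\mathscr{H}$. The decomposition for $G^0$ yields the central decomposition of $\mathscr{H}$ in the same way. Since $\Hom_G(P,\pi)\cong\Hom_{G^0}(P^0,\pi^0)$, the assertion follows from the uniqueness of the central decomposition.
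\end{proof}

We can now say exactly which semisimple characters occur in distinguished representations.

\begin{corollary}\label{cor:exist}
Let $\chi$ be unitary. There is an irreducible $\pi\in\Rep_\Sigma(G)$ with $\Hom_H(\pi,\chi)\neq0$ if and only if some $G$-conjugate of $\Sigma$ is $\sigma$-symmetric.
\end{corollary}

\begin{proof}
The condition says that $\X\neq\emptyset$, so it is necessary by Theorem~\ref{thm:main}. If it holds, then $L^2(H\backslash G,\chi)_\Sigma\neq0$ by Proposition~\ref{prop:one}. Almost every representation in the decomposition of this space embeds in $\Ind_H^G\chi$ \cite{Ber}.
\end{proof}

The last corollary is a $p$-adic counterpart of Flensted-Jensen's construction of discrete series for real symmetric spaces. That data of this kind should yield relatively supercuspidal representations is an idea of Murnaghan; see \cite{Mur}.

\begin{corollary}
Let $\chi$ be unitary. Let $\mathbf{A}$ be an $F$-torus that is maximal, over $\bar F$, among the tori of $\bG$ inverted by $\sigma$, and suppose that $A$ is compact modulo $Z$. Then there is a $\sigma$-symmetric $\Sigma$ with $\bG^0=\mathrm{Cent}_\bG(\mathbf{A})$. For any such $\Sigma$, some irreducible $\pi\in\Rep_\Sigma(G)$ has $\Hom_H(\pi,\chi)\neq0$, and for every irreducible $\pi\in\Rep_\Sigma(G)$ all elements of $\Hom_H(\pi,\chi)$ are cuspidal.
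\end{corollary}

\begin{proof}
Put $\bG^0=\mathrm{Cent}_\bG(\mathbf{A})$. By maximality of $\mathbf{A}$, the involution $\sigma$ is trivial on $\bG^0_\der$. The quotient $\mathbf{A}'=\bG^0/(\bG^0)^\sigma$ is a torus, isogenous to $\mathbf{A}$.

Let $\mathbf{T}$ be a maximal $F$-torus of $\bG^0$, split by $E$. For each root $\alpha$ outside $\bG^0$, the coroot $\alpha^\vee$ has nontrivial image in $\mathbf{A}'$. So $N_{E/F}(\alpha^\vee(1+\fp_E))$ has infinite image in $A'$. A group is never a finite union of subgroups of infinite index. Hence some unitary character of $A'$ is nontrivial on all of these images. The Howe factorization \cite[Prop.~3.6.7]{Kal} of its pullback to $T$ gives a truncated datum with smallest group $\bG^0$, for which $\phi$ agrees with that character on $T_{0+}$. The character is inverted by $\sigma$, and it determines the groups $\bG^i$. So the datum is $\sigma$-symmetric.

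Now let $\Sigma$ be any such datum, and let $g\in\X$. By Lemma~\ref{lem:unique}(i), $\sigma_g$ inverts $\mathbf{A}$. Since $\sigma_g$ is conjugate to $\sigma$, the torus $\mathbf{A}$ is again maximal with this property. Therefore $AH_g$ has finite index in $G^0$, and $ZH_g\backslash G^0$ is compact. Apply Theorem~\ref{thm:L2}(i) and Corollary~\ref{cor:exist}.
\end{proof}

\begin{remark}
Twisting $\pi$ extends Theorem~\ref{thm:main} to any character of $H$ that is the product of a depth-zero character and the restriction of a character of $G$.

Two problems are not solved here. The first is the depth-zero problem itself; see \cite{Bro} for results on Iwahori-spherical representations. The second is the full branching problem of \cite{LN}, in which $\chi$ is replaced by an infinite-dimensional representation, or $\sigma$ by a larger group of automorphisms. In that setting the isotropic subspace that replaces $\Lambda_\sigma$ need not be Lagrangian, and Proposition~\ref{prop:support} has no direct analogue.
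\end{remark}

\begin{thebibliography}{AFMO}

\bibitem[AFMO]{AFMO} J.~D. Adler, J.~Fintzen, M.~Mishra and K.~Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.

\bibitem[AR]{AR} J.~D. Adler and A.~Roche, \emph{An intertwining result for $p$-adic groups}, Canad. J. Math. \textbf{52} (2000).

\bibitem[Ber]{Ber} J.~Bernstein, \emph{On the support of Plancherel measure}, J. Geom. Phys. \textbf{5} (1988).

\bibitem[BN]{BN} A.~Bourgeois and M.~Nevins, \emph{Lifting semisimple characters of $p$-adic types from fixed-point subgroups}, arXiv:2602.13018.

\bibitem[Bro]{Bro} P.~Broussous, \emph{On the distinction of Iwahori-spherical representations}, arXiv:2012.01200.

\bibitem[BHK]{BHK} C.~J. Bushnell, G.~Henniart and P.~C. Kutzko, \emph{Types and explicit Plancherel formul\ae\ for reductive $p$-adic groups}, Clay Math. Proc. \textbf{13} (2011).

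\bibitem[Chi]{Chi} G.~Chinello, \emph{Blocks of the category of smooth $\ell$-modular representations of $\mathrm{GL}(n,F)$ and its inner forms: reduction to level $0$}, Algebra Number Theory \textbf{12} (2018).

\bibitem[Fin1]{Fin1} J.~Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. \textbf{193} (2021).

\bibitem[Fin2]{Fin2} J.~Fintzen, \emph{On the construction of tame supercuspidal representations}, Compos. Math. \textbf{157} (2021).

\bibitem[FKS]{FKS} J.~Fintzen, T.~Kaletha and L.~Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. \textbf{172} (2023).

\bibitem[HL]{HL} J.~Hakim and J.~Lansky, \emph{Distinguished tame supercuspidal representations and odd orthogonal periods}, Represent. Theory \textbf{16} (2012).

\bibitem[HM]{HM} J.~Hakim and F.~Murnaghan, \emph{Distinguished tame supercuspidal representations}, Int. Math. Res. Pap. (2008), no.~2.

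\bibitem[Kal]{Kal} T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[KT]{KT} S.~Kato and K.~Takano, \emph{Subrepresentation theorem for $p$-adic symmetric spaces}, Int. Math. Res. Not. (2008), no.~11.

\bibitem[KY]{KY} J.-L. Kim and J.-K. Yu, \emph{Construction of tame types}, Progr. Math. \textbf{323} (2017).

\bibitem[Kud]{Kud} S.~S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. \textbf{87} (1994).

\bibitem[LN]{LN} P.~Latham and M.~Nevins, \emph{Restricting admissible representations to fixed-point subgroups}, arXiv:2104.01510.

\bibitem[MVW]{MVW} C.~M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. \textbf{1291}, Springer, 1987.

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996).

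\bibitem[Mur]{Mur} F.~Murnaghan, \emph{Distinguished positive regular representations}, Bull. Iranian Math. Soc. \textbf{43} (2017).

\bibitem[SS]{SS} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).

\bibitem[Yu]{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001).

\end{thebibliography}

\end{document}
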